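# MODULAR SYMBOLS, μ–INVARIANTS, AND LOCALLY CORRECTABLE CODES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reduce Greenberg's conjecture on the analytic $\mu$–invariant of an elliptic curve, at every prime $p\ge5$, to a problem of linear algebra. From any counterexample we construct linear locally correctable codes over $\mathbf F_p$ with a bounded number of queries, of arbitrarily large dimension $r$, and of length at most $r^{3+\varepsilon}$. All known codes with a bounded number of queries have length exponential in a power of $r$. The same reduction applies to the signed $\mu$–invariants at supersingular primes, and to the analog of Washington's theorem for elliptic curves. The proof rests on an estimate of Gauss–Kuzmin type for fractions with one denominator and congruence subgroups of growing level.

## §0. Introduction and summary

Manin and Marcolli [ManMar] control averages of modular symbols by cutting a geodesic at the convergents of its endpoint and studying the cosets in which the resulting matrices fall. A central arithmetic question about modular symbols is of another nature: can a short sum of them be always divisible by a given prime? Greenberg's conjecture $\mu=0$ is a statement of this kind. It is not known to follow from the distribution of the individual pieces of a geodesic, since the residue of the sum depends on all the pieces together.

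We show that the distribution of individual pieces nevertheless severely restricts a counterexample. It would produce error correcting codes of almost cubic length which can be corrected by reading a bounded number of letters.

The reduction is unconditional. We do **not** prove Greenberg's conjecture itself, because the required lower bound for the length of codes is open.

**0.1. Modular symbols.** Let $F$ be a field. A *modular symbol* for $\Gamma\subset SL(2,\mathbf Z)$ is an $F$–valued function $\varphi\{x,x'\}$ of two points of $\mathbf P^1(\mathbf Q)$ such that
$$\varphi\{x,x'\}+\varphi\{x',x''\}=\varphi\{x,x''\},\qquad \varphi\{gx,gx'\}=\varphi\{x,x'\}\quad(g\in\Gamma).$$
Put $\varphi(x)=\varphi\{\infty,x\}$ and $\varphi[g]=\varphi\{x,gx\}$. The latter does not depend on $x$ and is a homomorphism $\Gamma\to F$ (cf. [Man]). If $\Gamma$ contains the translation by $1$, then $\varphi(x)$ makes sense for $x\in\mathbf Q_p/\mathbf Z_p=\mathbf Z[1/p]/\mathbf Z$. For $y$ in this group we also have the translated symbol
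$$\varphi^{(y)}\{x,x'\}=\varphi\{x+y,x'+y\}.$$

**0.1.1. Three conjectures.** Let $E/\mathbf Q$ be an elliptic curve of conductor $N_E$ with newform $f_E=\sum a_ne(nz)$, where $e(z)=e^{2\pi iz}$. Let $p\ge5$ be a prime, and $\ell$ an odd prime such that $E[\ell]$ is irreducible. Put
$$[x]^\pm=\frac{\pi i}{\Omega^\pm}\left(\int_{i\infty}^x f_E\,dz\pm\int_{i\infty}^{-x}f_E\,dz\right),$$
with $\Omega^\pm$ chosen so that these numbers generate $\mathbf Z_{(\ell)}$. The following statements are expected to hold.

(a) Let $\ell=p$ be a prime of good ordinary or multiplicative reduction, and $\beta$ the unit root of Frobenius. Consider the measure on $\mathbf Z_p^\times$ given by (see [MTT])
$$b+p^n\mathbf Z_p\mapsto\beta^{-n}\big([b/p^n]^\pm-\beta^{-1}[b/p^{n-1}]^\pm\big),\tag{0.1}$$
where the second term is omitted if $p\mid N_E$. Multiply it by a power $\omega^\kappa$ of the Teichmüller character, with $(-1)^\kappa=\pm$. *Then its image on $\mathbf Z_p^\times/\mu_{p-1}$ is not divisible by $p$.*

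(b) Let $\ell=p$ be a prime of supersingular reduction. *Then neither of Pollack's signed $p$–adic $L$–functions [Po] is divisible by $p$.*

(c) Let $\ell\ne p$ and $p\nmid N_E$, and fix a place of $\overline{\mathbf Q}$ above $\ell$. *Then the number*
$$\sum_{b \bmod p^n}\chi(b)\,[b/p^n]^{\chi(-1)}\tag{0.2}$$
*is a unit for all but finitely many primitive characters $\chi$ of $p$–power conductor $p^n$.* Up to sign, (0.2) is $\tau(\chi)L(E,\bar\chi,1)/\Omega^\pm$.

For $\kappa=0$, (a) is the analytic form of Greenberg's conjecture [Gr]. See [GrVa] for the comparison with Néron periods and [Ka] for the passage to Selmer groups. For Dirichlet $L$–functions, the analogs of (a) and (c) are the theorems of Ferrero–Washington [FeWa] and Washington [Wa].

For elliptic curves, He and Yan [HeYa] recently proved the corresponding statements for $p=2,3$, continuing the homological approach of [KiSu]. For $p\ge5$ they derive them from a conjecture on the joint distribution of cusps in noncongruence coverings. Geng and Zhai [GeZh], improving on [Ch], proved Greenberg's conjecture and (b) for all $p$ sufficiently large in terms of $E$. To our knowledge, none of the three statements is known for all curves at any single prime $p\ge5$.

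**0.2. Locally correctable codes.** A subspace $C\subset F^B$ of dimension $r$ is called a *$(w,\delta)$–correctable code* of length $B$ if for every coordinate there is a random set $Q$ of at most $w$ coordinates such that:

(i) on $C$, the given coordinate is a linear combination of the coordinates in $Q$;

(ii) each coordinate belongs to $Q$ with probability at most $1/(\delta B)$.

Thus, if $\delta B/3$ letters of a code word are corrupted, any letter can be recovered with probability $\ge2/3$ by reading $w$ letters (cf. [KaTr]).

Fix a finite field $F$ and the numbers $w,\delta$. All known families, such as the Reed–Muller codes, have $B\ge\exp(r^c)$ for some $c>0$. Such growth is necessary for $w\le3$ (see [KoMa]). For larger $w$ only weak polynomial bounds are known, for example $r\ll B^{1-2/w}\log B$ for binary codes and even $w$ ([KeWo]; see also [AlGu]).

Our main result is the following.

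**0.2.1. Theorem.** *Assume that one of the statements* (a), (b), (c) *fails for some $E,p,\ell$. Then for every $\varepsilon\in(0,1)$ there exist $w$, $\delta>0$, and $(w,\delta)$–correctable codes over $\mathbf F_\ell$ of arbitrarily large dimension $r$ and of length*
$$B\le r^{3+\varepsilon}.$$
*In cases* (a) *and* (b) *one can take $w=\lfloor10^5p^2/\varepsilon\rfloor$.*

**0.2.2. Corollary.** *Fix $p\ge5$ and $\varepsilon\in(0,1)$, and put $w=\lfloor10^5p^2/\varepsilon\rfloor$. Assume that for each $\delta>0$, all $(w,\delta)$–correctable codes over $\mathbf F_p$ of sufficiently large dimension $r$ have length greater than $r^{3+\varepsilon}$. Then* (a) *and* (b) *hold at $p$ for all elliptic curves to which they apply.*

We know of no earlier connection between these two subjects. On the side of coding theory, the closest idea known to us is Efremenko's construction of codes from sparse elements of group algebras [Ef].

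**0.3. Linear relations between modular symbols.** The theorem is deduced from a statement in which Hecke operators do not appear. Fix $N\ge1$. For $m\ge1$ put $M=Np^{2m}$ and
$$\Gamma_m=\left\{\pm\begin{pmatrix}a&*\\c&d\end{pmatrix}\in SL(2,\mathbf Z)\ \Big|\ c\equiv0\ (M),\ \ a\equiv d\equiv1\ (Np^m)\right\}.$$
Let $\mathbf P_m=\Gamma_m\backslash SL(2,\mathbf Z)$. Then $|\mathbf P_m|\ll p^{3m}$, and $\Gamma_m$ contains $\Gamma(M)$ and the translation by $1$. Translations by $y\in p^{-m}\mathbf Z$ normalize $\Gamma_m$. Hence, if $\varphi$ is a symbol for $\Gamma_1(N)$, the corresponding $\varphi^{(y)}$ are symbols for $\Gamma_m$.

**0.3.1. Theorem.** *Let $\varphi_1,\dots,\varphi_k$ be symbols for $\Gamma_1(N)$ with values in a finite field $F$. Let $\alpha_1,\dots,\alpha_k\in\mathbf Z_p^\times$ be such that all ratios $\alpha_i/\alpha_j$, $i\ne j$, are irrational algebraic numbers of degree $\le D$. Let $s\ge1$ and $b_0\in\mathbf Z_p^\times$. Assume:*

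(A) *for infinitely many $n$,*
$$\sum_{i=1}^k\varphi_i(\alpha_ib/p^n)=0\qquad\text{for all } b\equiv b_0\ (p^s);\tag{0.3}$$

(B) *for large $m$, the homomorphisms $\varphi_1^{(y)}[\,\cdot\,]:\Gamma_m\to F$, $y\in p^{-m}\mathbf Z/\mathbf Z$, span a space of dimension $\gg p^m$.*

*Then for every $\varepsilon\in(0,1)$ there exist $\delta>0$ and $(w,\delta)$–correctable codes over $F$ with $w\le10^5kD/\varepsilon$, of arbitrarily large dimension $r$ and of length $\le r^{3+\varepsilon}$.*

The letters of the code are periods along short loops on the modular curve of $\Gamma_m$. To recover the period along $g\in\Gamma_m$, we write (0.3) for a random fraction $x=b/p^n$ and for a second fraction $x'$ close to $gx$. The geodesics going to $gx$ and to $x'$ have a long common part, which cancels when we subtract. What remains is the loop $g$ and a bounded number of short pieces.

It then suffices to show that each piece, taken separately, does not remember $g$. This is proved in §1. The codes are constructed in §2, and §3 treats elliptic curves.

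## §1. Cosets along geodesics with a fixed denominator

**1.1. Frames.** Put
$$U(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad A(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad W(\lambda)=\begin{pmatrix}0&-1/\lambda\\ \lambda&0\end{pmatrix},$$
and let $\bar U(x)$ be the transpose of $U(x)$. Let $q=p^n$. We denote by $\mathbf E_b$ the mean over $b\in(\mathbf Z/q)^\times$.

We will use a smoothed version of the matrices of convergents. For $R\ge1$ let $X_R$ be the set of $g\in SL(2,\mathbf R)$ such that all nonzero vectors of $g^{-1}\mathbf Z^2$ have sup–norm $\ge1/R$. It is compact modulo $SL(2,\mathbf Z)$.

There is a smooth function $f\ge0$, with compact support on which the lower left entry is positive, such that
$$\sum_{\gamma\in SL(2,\mathbf Z)}f(\gamma^{-1}g)\le1,\quad\text{with equality for } g\in X_R.\tag{1.1}$$
Indeed, every orbit contains a matrix with positive lower left entry. So there is a function $f_0\ge0$ with such support whose sum $F_0$ over $SL(2,\mathbf Z)$ is $\ge1$ on $X_R$. Take $f=f_0\cdot\theta(F_0)$, where $\theta\ge0$ is smooth, $u\,\theta(u)\le1$ for all $u$, and $\theta(u)=1/u$ for $u\ge1$.

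A *frame of $x$ at height $y$* is a random matrix which equals $\gamma\in SL(2,\mathbf Z)$ with probability $f(\gamma^{-1}U(x)A(y))$. With the remaining probability it is undefined.

**1.1.1. Lemma.** *For $q^{-2}\le y\le1$, the proportion of $b\in(\mathbf Z/q)^\times$ with $U(b/q)A(y)\notin X_R$ is at most $4/R^2$.*

**Proof.** For such $b$ there are integers $v,z$ with
$$0<v<1/(R\sqrt y),\qquad |z|<q\sqrt y/R,\qquad vb\equiv z\ (q).$$
Since $v<q$, we have $z\ne0$. For a given $v$, the number $z$ must be a multiple of $(v,q)$, and each such $z$ gives $(v,q)$ values of $b$. Hence each $v$ accounts for at most $2q\sqrt y/R$ values of $b$. The total is at most $2q/R^2$.

**1.2. The main estimate.** Fix a compact set $\mathcal K\subset SL(2,\mathbf R)$ on which the lower left entry is positive. In this subsection $f$ is any smooth function supported in $\mathcal K$, and $\|f\|$ is its $C^5$–norm. For a set $t\subset SL(2,\mathbf Z)$ put
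$$f_t(g)=\sum_{\gamma\in t}f(\gamma^{-1}g).$$
The number of nonzero terms is bounded in terms of $\mathcal K$. For an integer $h$, denote by $\langle h\rangle$ its distance from $(q/p)\mathbf Z$.

**1.2.1. Proposition.** *Let $t$ be a union of cosets $\Gamma_m\gamma$, and let $q^{-2}\le y\le1$. Let $p^v$ be the exact power of $p$ dividing $h$, and assume that $p^vM<q$. Then*
$$\Big|\mathbf E_b\,f_t\big(U(b/q)A(y)\big)\,e(hb/q)\Big|\ll\|f\|\,M^2p^{v/2}\Big(\min\big(y,\langle h\rangle^{-1}\big)^{1/5}+q^{-1/25}\Big).\tag{1.2}$$
*The implied constant depends only on $N,p,\mathcal K$.*

**Proof.** The method is the standard one for Poincaré series. We use Weil's bound for Kloosterman sums ([IwKo], Corollary 11.12),
$$|S(\mu,\nu;c)|\le\tau(c)\,(\mu,\nu,c)^{1/2}c^{1/2},$$
where $\tau(c)$ is the number of divisors. We may assume that $\|f\|=1$. Below $\eta>0$ is arbitrarily small.

(i) *Fourier coefficients.* The function $x\mapsto f_t(U(x)A(y))$ has period $1$. We claim that its Fourier coefficients satisfy
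$$\hat f_t(\nu)\ll M\,y^{1/5}(1+|\nu|y)^{-2}\qquad(\nu\ne0).\tag{1.3}$$
Write $\gamma^{-1}=\begin{pmatrix}a&*\\c&d\end{pmatrix}$. Only $0<c\ll y^{-1/2}$ contribute, and
$$\gamma^{-1}U(x)A(y)=U(a/c)\,W(c\sqrt y)\,U\big((x+d/c)/y\big).$$
Put
$$\tilde f(\mu,\lambda,\xi)=\iint f\big(U(u)W(\lambda)U(u')\big)\,e(-\mu u-\xi u')\,du\,du'\ll(1+|\mu|)^{-2}(1+|\xi|)^{-3}.$$
Unfold the integral over $0\le x\le M$, and apply Poisson summation in $a$ along residue classes modulo $cM$. This gives
$$\hat f_t(\nu)=\frac y{M^2}\sum_c\sum_{\mu\in\mathbf Z}\tilde f(\mu/M,c\sqrt y,\nu y)\sum_{a,d\bmod cM}e\Big(\frac{\mu a+\nu Md}{cM}\Big),$$
where $ad\equiv1\ (c)$ and the corresponding $\gamma$ lies in $t$.

Write $c=c_1c_2$, where $c_1$ is composed of primes dividing $M$ and $(c_2,M)=1$. The condition $\gamma\in t$ depends only on $\gamma$ modulo $M$, hence only on $a,d$ modulo $c_1M$. By the Chinese remainder theorem the inner sum is a product of two factors. One has at most $c_1M^2$ terms, and the other is a Kloosterman sum modulo $c_2$. So the inner sum is at most
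$$c_1M^2\,\tau(c_2)\,(\nu,c_2)^{1/2}c_2^{1/2}.$$
The sum of these bounds over $c\le Z$ is
$$\ll M^2Z^{3/2+\eta}\,\tau(|\nu|)\sum_{c_1}c_1^{-1/2}.$$
The last series converges, since $c_1$ involves only primes dividing $Np$. Taking $Z\ll y^{-1/2}$ and summing over $\mu$, we get
$$\hat f_t(\nu)\ll My^{1/4-\eta}|\nu|^\eta(1+|\nu|y)^{-3},$$
which implies (1.3).

(ii) *The range $y\ge q^{-11/10}$.* The mean $\mathbf E_b\,e((\nu+h)b/q)$ vanishes unless $\nu\equiv-h\ (q/p)$. All such $\nu$ are nonzero, because $p^vM<q$. By (1.3), the left hand side of (1.2) is
$$\ll My^{1/5}\Big((1+\langle h\rangle y)^{-2}+\frac1{qy}\Big)\ll M\Big(\min(y,\langle h\rangle^{-1})^{1/5}+q^{-3/25}\Big).$$

(iii) *The range $y<q^{-11/10}$.* Here we look at the geodesic from its other end. Put $y'=1/(q^2y)$, so that $q^{-9/10}<y'\le1$.

We may let $b$ run over the units modulo $qM$. Choose $d$ with $bd\equiv1\ (qM)$ and put
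$$\gamma_b=\begin{pmatrix}b&(bd-1)/q\\q&d\end{pmatrix}.$$
Then
$$U(b/q)A(y)=\gamma_b\,U(-d/q)\,A(y')\,W(1)^{-1},$$
and $\gamma_b\bmod M$ depends only on $b\bmod M$. Therefore, on each class of $b$ modulo $M$,
$$f_t\big(U(b/q)A(y)\big)=G(d/q),\qquad G(x)=f_{\gamma_b^{-1}t}\big(U(-x)A(y')W(1)^{-1}\big).$$
The function $G$ has period $M$, and $G\ll1$, $G'\ll1/y'$. Write $G(x)=\sum G_\mu e(\mu x/M)$. Parseval's identity for $G$ and $G'$, together with Cauchy's inequality, gives $\sum|G_\mu|\ll(M/y')^{1/2}$.

Now detect the class of $b$ modulo $M$ by additive characters. The sum over $b$ becomes a combination of the sums $S(hM+jq,\mu;qM)$, $j\bmod M$. Since $p^vM<q$, we have $(hM+jq,qM)\le p^vM$. Summing over the classes, we find that the left hand side of (1.2) is
$$\ll M\,(M/y')^{1/2}(qM)^{-1/2+\eta}(p^vM)^{1/2}\ll M^2p^{v/2}q^{-1/25}.$$
This completes the proof.

## §2. Construction of the codes

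In this section we prove Theorem 0.3.1.

**2.1. Parameters.** Let $n$ be a large integer for which (0.3) holds. Put
$$q=p^n,\qquad m=\Big\lfloor\frac n{3000D}\Big\rfloor,\qquad T=8\Big\lceil\frac{3750D}\varepsilon\Big\rceil,\qquad K=q^{2/T},\qquad y_j=K^{-j}\quad(0\le j\le T).$$
Then
$$y_0=1,\qquad y_{T/8}=q^{-1/4},\qquad y_T=q^{-2},\qquad K\ll p^{\varepsilon m/5}.$$
The number $R$ of 1.1 will be chosen in terms of $k,T,p^s$, and $f$ is the function (1.1). Implied constants are independent of $n$.

**2.2. The code.** For $\xi=(\xi_y)$, where $y\in p^{-m}\mathbf Z/\mathbf Z$ and $\xi_y\in F$, put
$$\Phi_i=\sum_y\xi_y\,\varphi_i^{(\alpha_iy)}.$$
These are symbols for $\Gamma_m$ depending linearly on $\xi$. Since $n-m\ge s$, we can apply (0.3) to $b+qy$, and we obtain
$$\sum_i\Phi_i(\alpha_ib/q)=0\qquad\text{for all }\xi\text{ and all } b\equiv b_0\ (p^s).\tag{2.1}$$

Each $t\in\mathbf P_m$ has a representative $\tilde t$ with entries $\ll M^3$. To see this, lift the lower row modulo $M$ to a coprime pair of size $\ll M^2$, complete it to a matrix, and multiply on the left by a suitable $U(e)$, $0\le e<M$.

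In every $\Gamma_m$–orbit of cusps choose one cusp of the form $\tilde t\infty$, and denote by $\tilde z$ the chosen cusp equivalent to $z$. Put
$$\Phi_i^\flat\{z,z'\}=\Phi_i\{z,z'\}-\Phi_i\{\tilde z,\tilde z'\}.$$
This is again a symbol for $\Gamma_m$. It agrees with $\Phi_i$ on pairs of equivalent cusps.

Let $\Omega$ be the set of quadruples $(i,t,u,v)$, where $1\le i\le k$, $t\in\mathbf P_m$, and $u,v$ are cusps of height $\le K$. Our code is the image of the linear map
$$\xi\mapsto\big(\Phi_i^\flat\{\tilde tu,\tilde tv\}\big)_{(i,t,u,v)\in\Omega},\tag{2.2}$$
except that some coordinates will be repeated at the end. We have
$$|\Omega|\ll p^{3m}K^4\ll p^{(3+4\varepsilon/5)m}.\tag{2.3}$$
By the continued fraction algorithm, the coordinates $(1,t,0,\infty)$ determine $\Phi_1^\flat$, and hence the homomorphism $\Phi_1[\,\cdot\,]$. By (B), the dimension of the code is $r\gg p^m$.

**2.2.1. Lemma.** *Every coordinate in (2.2) has the form $\Phi_i[g]$, where $g\in\Gamma_m$ does not depend on $\xi$ and has entries of absolute value at most $M^{15}$.*

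**Proof.** A cusp $z=\tilde tu$ equals $\gamma\infty$ for a matrix $\gamma$ with entries $\ll M^3K$. Let $\tilde z=\tilde t_1\infty$. For some $0\le e<M$, the matrix $g_z=\gamma U(e)\tilde t_1^{-1}$ lies in $\Gamma_m$. It maps $\tilde z$ to $z$, and its entries are $\ll M^7K$. Now
$$\Phi_i^\flat\{z,z'\}=\Phi_i[g_{z'}g_z^{-1}],$$
and $K^2=o(M)$.

**2.3. The correcting identity.** Fix a coordinate $\Phi_i[g]$ as in the Lemma. From now on we use only (2.1), in which the indices play symmetric roles. After renumbering and rescaling $b$, we may assume that $i=1$ and $\alpha_1=1$.

Let $(c,d)$ be the lower row of $g$. If $c=0$, the coordinate is zero and we take $Q$ empty. Otherwise we may assume $c>0$.

Let $j_0$ be the least integer with $\Delta:=K^{j_0/2}\ge M^{15}$. Replacing $g$ by $gU(e)$ does not change $\Phi_1[g]$, so we may assume that $\Delta\le d<2\Delta$. Then
$$\Delta\le cx+d\le3\Delta\qquad(0\le x\le1).\tag{2.4}$$

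Let $P$ be the largest power of $p$ dividing $M$. Choose $b$ at random among the integers $0\le b<q$ with $b\equiv b_0\ (p^s)$, and put $x=b/q$. Let $b'$ be the least integer with
$$b'\ge q\cdot gx,\qquad b'\equiv b\ (P),$$
and put $x'=b'/q$. Thus $0\le x'-gx<P/q$.

Two fractions with denominator $q$ and numerators congruent modulo $P$ are $\Gamma_m$–equivalent. Indeed, after an integer translation their numerators become congruent modulo $M$. Subtracting the relations (2.1) for $b$ and $b'$, we therefore get
$$\sum_i\Phi_i^\flat\{\alpha_ix,\alpha_ix'\}=0.$$
For any cusp $z$ we have $\Phi_1[g]=\Phi_1^\flat\{z,gz\}$. Hence
$$\Phi_1[g]=\Phi_1^\flat\{z,x\}-\Phi_1^\flat\{gz,x'\}+\sum_{i\ge2}\Big(\Phi_i^\flat\{\infty,\alpha_ix\}-\Phi_i^\flat\{\infty,\alpha_ix'\}\Big).\tag{2.5}$$

**2.4. Cutting the paths.** Given $b$, choose the following frames independently:

- for $\alpha_ix$ and $\alpha_ix'$ with $i\ge2$, at all heights $y_j$;
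- for $x$, at the heights $y_j$ with $j\ge T/8$;
- for $x'$, at the heights $y_j$ with $j\ge T/8+j_0$.

Assume for the moment that all these frames are defined.

Let $\gamma_j$ be the frames of one of these $2k$ fractions, say $x''$. The matrices $\gamma_j^{-1}U(x'')A(y_j)$ are bounded. It follows that $\gamma_j^{-1}\gamma_{j+1}$ has entries $\ll K^{1/2}$. Applying the bounded matrices with $j=0$ and $j=T$ to the vectors $(1,0)$ and $(0,1)$ respectively, we see that the cusps $\gamma_0^{-1}\infty$ and $\gamma_T^{-1}x''$ have bounded height.

Cut the path to $x''$ at the cusps $\gamma_j\infty$. Each piece then has the form $\{\gamma_ju,\gamma_jv\}$, and is of one of two kinds:

(I) $u,v$ have bounded height;

(II) $u=\infty$ and $v=\sigma\infty$, where $\sigma=\gamma_j^{-1}\gamma_{j+1}$.

In (2.5) we take $z=\gamma\infty$, where $\gamma$ is the frame of $x$ at height $y=q^{-1/4}$. It remains to join $gz$ to $\gamma'\infty$, where $\gamma'$ is the frame of $x'$ at height $y_{T/8+j_0}=y/\Delta^2$. With $J=cx+d$, a direct multiplication gives
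$$(g\gamma)^{-1}U(x')A(y/\Delta^2)=\gamma^{-1}U(x)A(y)\cdot\bar U(-cy/J)\,U\big((x'-gx)J^2/y\big)\,A(J^2/\Delta^2).$$
By (2.4), and since $9P\Delta^2\le qy$, the right hand side is bounded. So $\gamma'^{-1}g\gamma$ is bounded, and the joining piece is of kind (I).

The value of $\Phi_i^\flat$ on a piece $\{\gamma_ju,\gamma_jv\}$ is the coordinate $(i,\Gamma_m\gamma_j,u,v)$. Thus (2.5) expresses $\Phi_1[g]$ through a random set $Q\subset\Omega$ with
$$|Q|\le2k(T+2)\le10^5kD/\varepsilon.$$

**2.5. Distribution of the pieces.** For $\sigma\in SL(2,\mathbf Z)$ with entries $\ll K^{1/2}$ put
$$f^\sigma(h)=f(h)\,f\big(\sigma^{-1}hA(1/K)\big).$$
This function is supported in the support of $f$, and $\|f^\sigma\|\ll K^5$.

For a given fraction $x''$, the probability that $\gamma_j\in t$ is $f_t(U(x'')A(y_j))$. The probability that $\gamma_j\in t$ and $\gamma_j^{-1}\gamma_{j+1}=\sigma$ is $f^\sigma_t(U(x'')A(y_j))$. Define
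$$\nu_j(t)=\mathbf E_b\,f_t\big(U(b/q)A(y_j)\big),\qquad\nu_j(t,\sigma)=\mathbf E_b\,f_t^\sigma\big(U(b/q)A(y_j)\big).$$
These are measures of total mass $\le1$, and they do not depend on $g$.

**2.5.1. Lemma.** *For every frame chosen in 2.4 we have*
$$\Pr(\gamma_j\in t)\le80p^s\,\nu_j(t)+O(p^{-24m}),$$
$$\Pr(\gamma_j\in t,\ \gamma_j^{-1}\gamma_{j+1}=\sigma)\le80p^s\,\nu_j(t,\sigma)+O(p^{-24m})\qquad(j<T),$$
$$\Pr(\gamma_j\text{ is undefined})\le320p^s/R^2+O(p^{-24m}).$$

**Proof.** Consider first the fractions $\alpha_ix$. The law of $\alpha_ib$ is at most $p^s$ times the uniform law on $(\mathbf Z/q)^\times$. The three inequalities follow from the definitions and Lemma 1.1.1.

We turn to $\alpha_ix'$. By (2.4), the derivative of $g$ on $[0,1]$ lies between $(3\Delta)^{-2}$ and $\Delta^{-2}$. Hence $x'$ lies in a fixed interval $I$ of length $2\Delta^{-2}$. Given $b'$, the number $b$ lies in one class modulo $P$ and in an interval of length $9\Delta^2P$. So each value of $b'$ has probability at most $10\Delta^2p^s/q$.

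Let $H=\lfloor\Delta^2/2\rfloor$, let $x_0$ be the midpoint of $I$, and consider the Fejér kernel
$$V(x)=\sum_{|h_0|<H}\big(1-|h_0|/H\big)\,e\big(h_0(x-x_0)\big).$$
It is nonnegative, and on $I$ it is at least $4H/\pi^2\ge\Delta^2/8$. Therefore, for any function $G\ge0$ on $(\mathbf Z/q)^\times$, the expectation of $G(\alpha_ib')$ is at most
$$80p^s\,\mathbf E_b\,G(\alpha_ib)V(b/q)\le80p^s\Big(\mathbf E_b\,G(b)+\sum_{0<|h_0|<H}\big|\mathbf E_b\,G(b)\,e(hb/q)\big|\Big),\tag{2.6}$$
where $h\equiv h_0\alpha_i^{-1}\ (q)$.

We take for $G(b)$ the value at $U(b/q)A(y_j)$ of $f_t$, of $f_t^\sigma$, or of $1-f_{SL(2,\mathbf Z)}$, and apply Proposition 1.2.1. Here $p^v<H\le M^{30}K$, so that $p^vM<q$. In particular, the constant $1$ in the third function contributes nothing to the sum over $h_0$.

If $i=1$, then $y_j\le q^{-1/4}$ by our choice of heights.

If $i\ge2$, let $\mathcal P(X,Y)$ be the homogenized minimal polynomial of $\alpha_i^{-1}$ over $\mathbf Z$. For every integer $h'\equiv h\ (q/p)$, the integer $\mathcal P(h',h_0)$ is divisible by $q/p$. It is nonzero, because $\alpha_i$ is irrational. Hence $\max(|h'|,H)\gg q^{1/D}$. Since $H\le q^{1/(2D)}$, we get $\langle h\rangle\gg q^{1/D}$.

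In both cases the bracket in (1.2) is $\ll q^{-1/(25D)}\le p^{-120m}$. Thus the sum over $h_0$ in (2.6) is
$$\ll H^{3/2}K^5M^2p^{-120m}\ll M^{48}p^{-120m}\ll p^{-24m}.$$
This proves the lemma.

**2.6. End of the proof of Theorem 0.3.1.** Choose $R$ so that
$$2k(T+1)\cdot320p^s/R^2\le1/4.$$
For large $n$, all frames are then defined with probability at least $1/2$. We condition on this event.

For $\omega=(i,t,u,v)\in\Omega$, let $\mu(\omega)$ be the sum of the following terms:

- $1/|\Omega|$;
- $\sum_j\nu_j(t)$, if $u,v$ satisfy the height bound in (I);
- $\sum_j\sum_{\sigma\infty=v}\nu_j(t,\sigma)$, if $u=\infty$.

The measure $\mu$ does not depend on the coordinate being corrected, and its total mass is $O(1)$. There are $O(K^2)$ matrices $\sigma$, and $K^2p^{-24m}\ll1/|\Omega|$. So Lemma 2.5.1 gives
$$\Pr(\omega\in Q)\ll\mu(\omega).$$

Repeat each coordinate $\omega$ exactly $\lceil|\Omega|\mu(\omega)\rceil$ times, and replace each element of $Q$ by a random copy of it. The resulting code has length $B\ll|\Omega|$. Each of its coordinates lies in $Q$ with probability $\ll1/|\Omega|\ll1/B$. Hence it is $(w,\delta)$–correctable, with $\delta>0$ independent of $n$.

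Finally, $r\gg p^m$ and (2.3) give $B\le r^{3+\varepsilon}$ for large $n$.

## §3. Elliptic curves

**3.1. Two lemmas.** We keep the notation of 0.1.1. Let $\varphi$ be the nonzero $\mathbf F_\ell$–valued symbol for $\Gamma_0(N_E)$ with $\varphi(x)\equiv[x]^\pm$, the sign being the relevant one. The two lemmas below are well known, and the second is a form of Ihara's lemma. We include the proofs.

**3.1.1. Lemma.** *Let $\psi$ be a linear combination over $\overline{\mathbf F}_\ell$ of the symbols $\varphi\{p^ix+y,\,p^ix'+y\}$, where $i\ge0$ and $y\in\mathbf Z[1/p]$. If $\psi[\,\cdot\,]$ vanishes on a congruence subgroup, then $\psi=0$.*

**Proof.** Choose $M'$ divisible by $\ell pN_E$ and by the denominators of the $y$, such that $\psi$ is invariant under $\Gamma(M')$ and $\psi[\,\cdot\,]$ vanishes there. Then $\psi(x)$ depends only on the $\Gamma(M')$–orbit of $x$.

For a prime $\lambda\equi1\ (M')$ consider the Hecke operator
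$$(T_\lambda\psi)\{x,x'\}=\psi\{\lambda x,\lambda x'\}+\sum_{j\bmod\lambda}\psi\Big\{\frac{x+jM'}\lambda,\frac{x'+jM'}\lambda\Big\}.$$
Since $(\lambda-1)y\in\mathbf Z$, we have $T_\lambda\psi=a_\lambda\psi$. On the other hand, the $\lambda+1$ images of a cusp $x$ are all $\Gamma(M')$–equivalent to $x$. Hence $T_\lambda\psi=(\lambda+1)\psi=2\psi$.

If $\psi\ne0$, it follows that $a_\lambda\equiv2\ (\ell)$ for all such $\lambda$. By Chebotarev's theorem, the normal subgroup $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q(\mu_{M'}))$ acts on $E[\ell]$ by unipotent matrices. By irreducibility it acts trivially. So the image of the Galois group is abelian, and it preserves the two eigenlines of complex conjugation. This is a contradiction.

**3.1.2. Lemma.** *Let $p\nmid N_E$. There is no symbol $\psi$ for $\Gamma_0(N_E)$ such that $\varphi\{x,x'\}=\psi\{px,px'\}$. Moreover, $\varphi^{(1/p)}\ne\varphi$.*

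**Proof.** If $\psi$ exists, then $\varphi$ is invariant under $\Gamma_0(N_E)$ and under its conjugate by $\mathrm{diag}(p,1)$. These two groups generate the subgroup of $SL(2,\mathbf Z[1/p])$ defined by $c\equiv0\ (N_E)$; see [Se2], Ch. II, §1.4. By the congruence subgroup property [Se1], $\varphi[\,\cdot\,]$ vanishes on a congruence subgroup. This contradicts Lemma 3.1.1.

Suppose now that $\varphi^{(1/p)}=\varphi$. Then $\psi\{x,x'\}=\varphi\{x/p,x'/p\}$ is invariant under $U(1)$ and under the matrices of $\Gamma_0(N_E)$ with upper right entry divisible by $p$. Together these generate $\Gamma_0(N_E)$, which contradicts the first assertion.

**3.2. Proof of Theorem 0.2.1 in cases (a) and (b).** Put $k=(p-1)/2$. Let $\alpha_1=1,\alpha_2,\dots,\alpha_k$ represent $\mu_{p-1}/\{\pm1\}$. Their ratios are irrational, of degree at most $D=k$. We apply Theorem 0.3.1 with $F=\mathbf F_p$, $N=pN_E$, $s=1$ and $b_0=1$.

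In the good ordinary case put
$$\varphi_1\{x,x'\}=\varphi\{x,x'\}-\beta^{-1}\varphi\{px,px'\}.$$
It is nonzero by Lemma 3.1.2. In the other cases put $\varphi_1=\varphi$.

*Condition* (A). Assume that (a) fails, and put $\varphi_i=\alpha_i^\kappa\varphi_1$. The image of the measure (0.1), twisted by $\omega^\kappa$, vanishes modulo $p$. The contributions of $\alpha_i$ and $-\alpha_i$ are equal, so this is exactly (0.3), for all $n$.

Assume that (b) fails, and put $\varphi_i=\varphi$. By [Po], Proposition 6.18, the Mazur–Tate elements of the layers of one parity are multiples of the image of the corresponding signed $L$–function. Hence they vanish modulo $p$. This is (0.3) for all large $n$ of one parity.

*Condition* (B). Consider
$$(U_p\varphi_1)\{x,x'\}=\sum_{j\bmod p}\varphi_1\{(x+j)/p,\,(x'+j)/p\}.$$
It equals $\beta\varphi_1\{x,x'\}$ in case (a), and $-\varphi\{px,px'\}$ in case (b). Thus $U_p\varphi_1\ne0$. If we had $\varphi_1^{(1/p)}=\varphi_1$, the $p$ summands would be equal and their sum would vanish. Hence $\varphi_1^{(1/p)}-\varphi_1\ne0$. By Lemma 3.1.1 this symbol defines a nonzero homomorphism on $\Gamma_m$.

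Translations by $p^{-m}\mathbf Z$ normalize $\Gamma_m$. Therefore the kernel of the map
$$\xi\mapsto\sum_y\xi_y\,\varphi_1^{(y)}[\,\cdot\,]$$
is an ideal of the group algebra
$$\mathbf F_p[p^{-m}\mathbf Z/\mathbf Z]=\mathbf F_p[X]/(X^{p^m}),$$
where $1+X$ is the translation by $p^{-m}$. We have just seen that this ideal does not contain $X^{p^{m-1}}=(1+X)^{p^{m-1}}-1$. So its codimension is greater than $p^{m-1}$, and (B) holds.

Since $kD\le p^2$, Theorem 0.3.1 gives the result. Corollary 0.2.2 follows.

**3.3. Proof of Theorem 0.2.1 in case (c).** The trace argument below is that of Washington and Sinnott ([Wa], [Si]). For modular symbols it appears in [KiSu] and [HeYa].

Put $F=\mathbf F_\ell(\mu_{p(p-1)})$, and let $p^s$ be the order of $\mu_{p^\infty}(F)$. We regard the characters $\chi$ as taking values in $\overline{\mathbf F}_\ell$.

*Condition* (A). Let $\chi$ have conductor $q=p^n$ with $n\ge2s$, and assume that (0.2) vanishes modulo the chosen place. For $z\in\mathbf Z_p^\times$, the value $\chi(z)$ lies in $F$ exactly when $z\in\mu_{p-1}(1+p^{n-s}\mathbf Z_p)$. Otherwise its trace to $F$ is zero. Also $\chi(1+jp^{n-s})=\zeta^j$, where $\zeta$ is a primitive $p^s$–th root of unity.

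Multiply (0.2) by $\chi(b)^{-1}$ and take the trace to $F$. The degree of the extension is a power of $p$, hence nonzero in $F$. We obtain, for every unit $b$,
$$\sum_{i=1}^k\chi(\alpha_i)\sum_{j\bmod p^s}\zeta^j\,\varphi\Big(\frac{\alpha_ib}q+\frac{\alpha_ibj}{p^s}\Big)=0.$$
If (c) fails, this holds for infinitely many $n$ with the same $\zeta$, the same sign, and the same values $\chi(\alpha_i)$. Thus, for any unit $b_0$, condition (A) holds for the symbols
$$\varphi_i=\chi(\alpha_i)\sum_{j\bmod p^s}\zeta^j\,\varphi^{(\alpha_ib_0j/p^s)}$$
of level $N=p^{2s}N_E$.

*Condition* (B). For a character $\theta$ of $p^{-m}\mathbf Z/\mathbf Z$ put $\varphi_\theta=\sum_y\theta(y)\varphi^{(y)}$. For $m=s$, the sum of $\varphi_\theta$ over all faithful $\theta$ equals
$$p^s\Big(\varphi-p^{-1}\sum_{j\bmod p}\varphi^{(j/p)}\Big).$$
This is nonzero, for otherwise $\varphi^{(1/p)}=\varphi$, contrary to Lemma 3.1.2. As $b_0$ varies, $\varphi_1$ runs over all $\varphi_\theta$ with faithful $\theta$. So we can choose $b_0$ such that $\varphi_1=\varphi_\theta\ne0$.

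Let $m\ge s$. The symbol $\varphi_1$ is a linear combination of the $\varphi_{\theta'}$, where $\theta'$ runs over the $p^{m-s}$ extensions of $\theta$ to $p^{-m}\mathbf Z/\mathbf Z$, and all the coefficients are nonzero. Hence at least one $\varphi_{\theta'}$ is nonzero.

A matrix of $\Gamma_0(p^{2m}N_E)$ with lower right entry $d$ transforms $\varphi^{(y)}$ into $\varphi^{(d^2y)}$. Letting $d$ run over $1+p^s\mathbf Z$ modulo $p^m$, we see that all the $\varphi_{\theta'}$ are nonzero. They are eigenvectors for the translations, with distinct characters. So the translates of $\varphi_1$ span a space of dimension $p^{m-s}$. By Lemma 3.1.1, this space injects into $\mathrm{Hom}(\Gamma_m,\overline{\mathbf F}_\ell)$. This proves (B).

Theorem 0.3.1 now gives codes over $F$. Write each letter in a basis of $F$ over $\mathbf F_\ell$. This multiplies $r$, $B$ and $w$ by $[F:\mathbf F_\ell]$, and completes the proof.

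**3.4. Comments.** (i) The conjecture of [HeYa] concerns the joint behavior of $k$ whole geodesics in a noncongruence covering. We have used only the distribution of one short piece at a time, on a congruence curve. The passage from one piece to their sum is exactly what is left to coding theory.

(ii) The exponent $3$ comes from comparing the index $p^{3m}$ of $\Gamma_m$ with the number $p^m$ of independent translates of an eigensymbol. The known bounds for many queries, of the form $r\ll B^{1-2/w}\log B$, do not reach it. Any lower bound $B\ge r^{3+\varepsilon}$ for large $r$, with $\varepsilon>0$ independent of $w$ and valid over all prime fields, would prove (a), (b) and (c) in full.
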